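\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IA}{\mathbb{A}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\ic}{\mathrm{IC}}
\DeclareMathOperator*{\Res}{Res}

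\begin{document}
\title{Hilbert schemes of singular divisors in Calabi-Yau threefolds and minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The localized equivariant Borel-Moore homology of the Hilbert schemes of points on the surface $z^r=x^{p-r}y^{q-r}$ is identified with the vacuum module of the $(p,q)$ minimal model of the $W$-algebra of $\mathfrak{gl}_r$. The irreducible modules of the model correspond to the equivariant rank one Cohen-Macaulay sheaves on this surface, and are realized by their Quot schemes. The construction is then extended to all simply laced Lie algebras: every irreducible module of every minimal model is the vanishing cycle cohomology of an explicit potential on Uhlenbeck spaces.
\end{abstract}

\tableofcontents

\section{Introduction}

The AGT correspondence \cite{AGT} identifies the equivariant homology of instanton moduli spaces with Verma modules over $W$-algebras. For $\mathfrak{gl}_r$ this is a theorem of Schiffmann and Vasserot \cite{SV} and of Maulik and Okounkov \cite{MO}. For simply laced groups it is due to Braverman, Finkelberg and Nakajima \cite{BFN}. Rapcak, Soibelman, Yang and Zhao \cite{RSYZ} proposed to attach vertex algebras in a similar way to divisors in Calabi-Yau threefolds. Chuang, Creutzig, Diaconescu and Soibelman \cite{CCDS} then showed that the Hilbert schemes of the divisor $z^r=0$ in $\IA^3$ produce the vacuum module of the $W$-algebra at generic level, and asked what other divisors produce.

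The $W$-algebras of rational conformal field theory, such as the Ising and Lee-Yang models, are not of this kind. They are proper simple quotients, which exist only at special levels. The goal of this paper is to find the geometry behind them and behind all of their irreducible modules.

In more detail, let $\fg$ be a simply laced simple Lie algebra with simple roots $\alpha_1,\dots,\alpha_\ell$, highest root $\theta$ and Coxeter number $h$. Fix coprime integers $p,q\geq h$. The \emph{minimal model} $W_{p,q}(\fg)$ is the simple quotient of the principal $W$-algebra $W^k(\fg)$ at level $k=-h+p/q$. Let $\mu,\nu$ be integral weights such that the integers
\begin{equation}\label{eq:labels}
m_i=(\alpha_i,\mu),\quad m_0=p-(\theta,\mu),\qquad n_i=(\alpha_i,\nu),\quad n_0=q-(\theta,\nu)
\end{equation}
are all positive. Let $L(\mu,\nu)$ be the irreducible $W^k(\fg)$-module with highest weight $\mu-\frac pq\nu-\rho$. By \cite{FKW,Ar1,Ar2}, $W_{p,q}(\fg)$ is rational, its irreducible modules are the $L(\mu,\nu)$, and its vacuum module is $L(\rho,\rho)$. For $\fg=\mathfrak{sl}_r$ the labels are compositions $\mathbf m=(m_i)$ of $p$ and $\mathbf n=(n_i)$ of $q$, indexed by $\IZ/r$. Two labels give isomorphic modules exactly when they differ by a simultaneous rotation.

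Throughout, $\bT_0=\IC^\times$ and $H^*(B\bT_0)=\IC[\hbar]$. The subscript $\loc$ denotes the quotient by $\hbar-1$. On graded $\IC[\hbar]$-modules this is an exact functor which kills torsion.

\subsection{The Hecke action}

Let $r\geq2$ and let $p,q\geq r$ be coprime. The grading
\begin{equation}\label{eq:grading}
\deg x=q,\qquad \deg y=-p,\qquad \deg z=p-q
\end{equation}
defines a $\bT_0$-action on $\IA^3$. It preserves the volume form and the singular surface
\[
D=D_{r,p,q}=\{z^r=x^{p-r}y^{q-r}\}.
\]
Each pair of compositions $(\mathbf m,\mathbf n)$ defines an equivariant sheaf on $D$,
\begin{equation}\label{eq:M}
M=M_{\mathbf m,\mathbf n}=\bigoplus_{i\in\IZ/r}\IC[x,y]\,v_i,\qquad z\,v_i=x^{m_i-1}y^{n_i-1}v_{i+1},
\end{equation}
with $\deg v_i-\deg v_{i+1}=qm_i-pn_i$. For $\mu=\nu=\rho$ this is $\CO_D$. Let $Quot_d(M)$ be the scheme of length $d$ quotients of $M$, and form the localized equivariant Borel-Moore homology
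\[
\bV_M=\bigoplus_{d\geq0}H^{\bT_0}(Quot_d(M))_\loc .
\]
Forgetting $z$ embeds $Quot_d(M)$ in the moduli space $\CM(r,d)$ of framed torsion free sheaves on $\IP^2$. The homology of the latter carries Hecke transformations $E_l,F_l$, $l\geq0$, and the operator $C$ of multiplication by the first Chern class of the tautological bundle. They are recalled in Section \ref{hecke}.

\begin{theo}\label{thmA}
Pushforward identifies $\bV_M$ with a subspace of $\bigoplus_dH^{\bT_0}(\CM(r,d))_\loc$ which is preserved by $E_l$, $F_l$ and $C$. No proper nonzero graded subspace of $\bV_M$ is preserved by $E_0$, $F_0$ and $C$.
\end{theo}

\subsection{The $W$-algebra action}

The algebra $W^k(\mathfrak{gl}_r)$ is the tensor product of $W^k(\mathfrak{sl}_r)$ with a rank one Heisenberg algebra. Let $\pi$ stand for a Fock module of the second factor. Its highest weight depends only on the degrees of the $v_i$.

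\begin{theo}\label{thmB}
$(i)$ Let $k=-r+p/q$. There is an action of $W^k(\mathfrak{gl}_r)$ on $\bV_M$ in which $E_0,F_0,C$ are given by the formulas \eqref{eq:modes}, and
\[
\bV_M\simeq L(\mu,\nu)\otimes\pi .
\]
In particular the Hilbert schemes of $D$ yield $W_{p,q}(\mathfrak{sl}_r)\otimes\pi$.

$(ii)$ The assignment $M\mapsto L(\mu,\nu)$ is a bijection from equivariant rank one maximal Cohen-Macaulay sheaves on $D$, up to isomorphism and shift of grading, to isomorphism classes of irreducible $W_{p,q}(\mathfrak{sl}_r)$-modules.
\end{theo}

\begin{coro}\label{euler}
Let $Q$ be the root lattice of $\mathfrak{sl}_r$ and let $\sigma=q\mu-p\nu$. The topological Euler characteristics of the Quot schemes satisfy
\[
\sum_{d\geq0}\chi(Quot_d(M))\,t^d=\prod_{n\geq1}(1-t^n)^{-r}
\sum_{w\in S_r}\sum_{\gamma\in Q}\mathrm{sgn}(w)\,
t^{(|q\,w\mu-p\nu+pq\gamma|^2-|\sigma|^2)/2pq}.
\]
\end{coro}

Up to a power of $t$ these series are weakly holomorphic modular forms of weight $-1/2$. For example, $D_{2,3,4}$ is the Whitney umbrella $z^2=xy^2$, and $W_{3,4}(\mathfrak{sl}_2)$ is the Ising model. The structure sheaf, the ideal $(x,z)$ and the normalization give the modules of conformal weight $0$, $\frac12$ and $\frac1{16}$. The cuspidal edge $z^2=y^3$ gives the Lee-Yang model.

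The conditions on $p,q$ which define the minimal models are also forced by the geometry.

\begin{theo}\label{thmC}
Let $\IC^\times$ act linearly and faithfully on $\IA^3$, preserving the volume form and fixing only the origin. Let $D$ be an invariant effective divisor which is singular at the origin. Then all Hilbert schemes of points of $D$ have finitely many fixed points if and only if, up to inverting the action, the formal germ of $D$ at the origin is equivariantly isomorphic to that of some $D_{r,p,q}$.
\end{theo}

\subsection{Simply laced groups}

For general $\fg$ there is no Quot scheme, but the matrix of $z$ in \eqref{eq:M} has an analogue. Let $e_1,\dots,e_\ell$ be simple root vectors, let $e_0$ be a root vector for $-\theta$, and set
\[
\Lambda=\sum_{i=0}^\ell x^{m_i-1}y^{n_i-1}e_i\in\fg[x,y].
\]
Let $G$ be the simply connected group of $\fg$. Let $\CU^d$ be the Uhlenbeck space of framed $G$-bundles with instanton number $d$, and $\ic_d$ its intersection complex. A framed bundle has two canonical trivializations near $x=y=\infty$, whose ratio is a series $S\in G(\IC[[x^{-1},y^{-1}]])$. Section \ref{potential} shows that
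\begin{equation}\label{eq:potential}
\CW=\text{the coefficient of $x^{-1}y^{-1}$ in }(\Lambda,\log S)
\end{equation}
is a regular function on $\CU^d$. It is invariant when $\bT_0$ acts on the plane by \eqref{eq:grading} and on the framing by the coweight $\sigma=q\mu-p\nu$. Let $\phi_\CW$ be the vanishing cycle functor. There are canonical maps
\begin{equation}\label{eq:maps}
\bM=\bigoplus_d IH^*_{\bT_0,c}(\CU^d)_\loc\ \longrightarrow\
\bV_\Lambda=\bigoplus_dH^*_{\bT_0}(\phi_\CW\ic_d)_\loc\ \longrightarrow\
\bM^\vee=\bigoplus_dIH^*_{\bT_0}(\CU^d)_\loc ,
\end{equation}
and the outer terms are $W^k(\fg)$-modules by \cite{BFN}.

\begin{theo}\label{thmD}
Let $\fg$ be simply laced, let $p,q\geq h$ be coprime, and let $\mu,\nu$ be as in \eqref{eq:labels}. The first map in \eqref{eq:maps} is surjective and the second is injective. For the unique $W^k(\fg)$-action compatible with these maps,
\[
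\bV_\Lambda\simeq L(\mu,\nu).
\]
Thus every irreducible module of every simply laced minimal model is a vanishing cycle cohomology.
\end{theo}

The proof identifies the $\bT_0$-fixed locus in $\CU^d$ with a union of open subsets of affine Schubert varieties. On these $\CW$ becomes a Whittaker character, which has no vanishing cycles except on the Schubert variety that is a point.

\subsection{Further remarks and open directions}

The combinatorics underlying Theorems \ref{thmA} and \ref{thmB} is known. The fixed points of $Quot_d(M)$ are the multipartitions on which Feigin, Feigin, Jimbo, Miwa and Mukhin \cite{FFJMM} constructed irreducible modules of the quantum toroidal algebra. They also proved that these multipartitions are counted by minimal model characters. The degenerate DAHA version is studied in \cite{FNMZ}. The same objects appear as periodic plane partitions in \cite{Pr,HM}, and as restrictions on instanton sums in \cite{AB,BF,BFS}. What is added here in type $A$ is the surface $D$, the moduli spaces whose homology these modules are, and the classification statements in Theorems \ref{thmB}$(ii)$ and \ref{thmC}. The strategy of restricting Hecke transformations from $\CM(r,d)$ is that of \cite{CCDS}.

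For $p=r$ the surface is a line times the curve $z^r=y^{q-r}$. Theorem \ref{thmB}$(ii)$ then amounts to the bijection between fixed Higgs bundles and representations observed by Fredrickson and Neitzke \cite{FN}; see also \cite{SXY}. Theorem \ref{thmB} constructs the representation from the fixed point, and extends the bijection to all $p$. Formulas similar to Corollary \ref{euler} for simple surface singularities are given in \cite{To,GNS}.

Theorem \ref{thmD} does not rely on a fixed point basis. That the relevant fixed loci should be pieces of Schubert varieties is an idea of Braverman, Finkelberg and Nakajima \cite{BFN2}, who carry it out for zastava spaces and propose it for $W$-algebras. Potentials on quiver varieties have been used to realize irreducible modules of quantum loop groups and shifted Yangians in \cite{VV,COZZ,Cao}.

All results below concern localized homology, and the action in Theorem \ref{thmD} is induced from that of \cite{BFN}. It would be interesting to have versions without localization, and parabolic versions for other nilpotent orbits.

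\section{Singular divisors and Cohen-Macaulay sheaves}

\subsection{Equivariant modules}

Let $R$ be the coordinate ring of $D$, and let $\zeta=xyz$, which has degree zero.

\begin{prop}\label{mcm}
Let $M$ be a finitely generated graded torsion free $R$-module of rank one. Then each graded piece $M_j$ is free of rank one over $\IC[\zeta]$. If $M$ is Cohen-Macaulay, then $M\simeq M_{\mathbf m,\mathbf n}$ for a pair $(\mathbf m,\mathbf n)$ which is unique up to simultaneous rotation.
\end{prop}

{\it Proof.} The ring $R$ embeds in $R[\zeta^{-1}]$, which is the group algebra of $\Gamma=\IZ^3/\IZ(p-r,q-r,-r)$. Since $p,q$ are coprime, the degree identifies $\Gamma/\IZ(1,1,1)=\IZ^2/\IZ(p,q)$ with $\IZ$. Hence $R[\zeta^{-1}]=\IC[\zeta^{\pm1},\eta^{\pm1}]$ for a Laurent monomial $\eta$ of degree one. As $\zeta$ is not invertible in $R$, one has $R_0=\IC[\zeta]$.

The graded module $M[\zeta^{-1}]$ is determined by its degree zero part, which is free of rank one over $\IC[\zeta^{\pm1}]$. So $M[\zeta^{-1}]\simeq R[\zeta^{-1}]$, uniquely up to a scalar multiple of a monomial. Each $M_j$ is finitely generated over $R_0$ and spans $\IC[\zeta^{\pm1}]\eta^j$ after inverting $\zeta$. Therefore $M_j=\IC[\zeta]\zeta^a\eta^j$ for some $a$.

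In particular $M$ is spanned by monomials. Sort them by cosets of the index $r$ subgroup of $\Gamma$ generated by $x,y$. This writes $M$ as a sum of $r$ monomial fractional ideals of $\IC[x,y]$, and $z$ maps each into the next. The module $M$ is Cohen-Macaulay exactly when it is locally free over $\IC[x,y]$, that is, when each summand is generated by one monomial $v_i$. The exponents in \eqref{eq:M} are then determined, and the equation of $D$ gives $\sum m_i=p$, $\sum n_i=q$.

\hfill $\Box$

\subsection{Fixed points of Quot schemes}

Fix $M=M_{\mathbf m,\mathbf n}$. The monomials $x^ay^bv_i$ will be called \emph{boxes}. By Proposition \ref{mcm}, the boxes of any given degree form a single \emph{chain} $s,\zeta s,\zeta^2s,\dots$.

An $r$-partition is a finite set $\lambda$ of boxes whose complement spans a $\IC[x,y]$-submodule $N_\lambda\subset M$. A box $s$ is \emph{addable} if $s\in N_\lambda\setminus(x,y)N_\lambda$. It is \emph{removable} if $s\notin N_\lambda$ and $xs,ys\in N_\lambda$. Call $\lambda$ \emph{admissible} if $zN_\lambda\subset N_\lambda$.

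\begin{lemm}\label{fixed}
The $\bT_0$-fixed points of $Quot_d(M)$ are the quotients $M/N_\lambda$ with $\lambda$ admissible of size $d$. If $d>0$, such a $\lambda$ contains an admissible $r$-partition of size $d-1$.
\end{lemm}

{\it Proof.} Let $N\subset M$ be a graded submodule of finite colength. Since $\deg x\neq0$, both $x$ and $\zeta$ act nilpotently on $M/N$. Hence each $N_j$ equals $\zeta^aM_j$ for some $a$, and $N$ is spanned by boxes. For the second claim, remove a box lying in the socle of the $R$-module $M/N_\lambda$.

\hfill $\Box$

\begin{lemm}\label{distinct}
Let $\lambda$ be admissible. The integers $\deg s$, for $s$ addable, and $\deg(xys')$, for $s'$ removable, are pairwise distinct.
\end{lemm}

{\it Proof.} Write $N=N_\lambda$. Since $\zeta N\subset(x,y)N$, an addable box is the first element of its chain which lies in $N$. If $s'$ is removable then $\zeta s'\in N$, so $s'$ is the last element of its chain outside $N$. Thus neither list has repetitions. Suppose $\deg s=\deg(xys')$. As $xys'\in(x,y)N$, one has $xys'=\zeta^as$ with $a\geq1$. Then $s'=\zeta^{a-1}zs\in N$, a contradiction.

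\hfill $\Box$

\subsection{Divisors with finite fixed loci}

{\it Proof of Theorem \ref{thmC}.} Fixed subschemes are supported at the origin, so the condition is sufficient by Lemma \ref{fixed}.

Conversely, suppose that all fixed loci are finite. The weights are nonzero, have sum zero and have no common factor. So they may be assumed to be \eqref{eq:grading}, with $0<p<q$ coprime. Let $f$ be a homogeneous equation of $D$. The following observation will be used twice.

\medskip
$(*)$ If $g_1,g_2$ are monomials of equal degree, neither dividing the other, then some monomial of $f$ divides $g_1$ or $g_2$.
\medskip

Indeed, otherwise $f$ lies in the ideal $\mathfrak a$ spanned by the monomials dividing neither. The ideals $\mathfrak a+(c_1g_1+c_2g_2)$ then form a projective line of fixed points.

Apply $(*)$ to $z^p$ and $y^{q-p}$. Exchanging $y$ and $z$ replaces $p$ by $q-p$, so one may assume that $f$ contains $z^r$ with $r\leq p$. Here $r\geq2$ because $D$ is singular. A monomial $x^ay^bz^c$ has the degree of $z^r$ if and only if
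\[
a=c-r+jp,\qquad b=c-r+jq
\]
for some $j\in\IZ$. It is divisible by $z^r$ if $j\leq0$, and by $x^{p-r}y^{q-r}$ if $j\geq1$. Hence
\[
f=z^rU_1-x^{p-r}y^{q-r}U_2
\]
with $U_1,U_2$ of degree zero and $U_1(0)\neq0$.

Now apply $(*)$ to $xyz$ and $x^py^q$. Neither is divisible by $z^r$, and neither has a proper divisor of degree zero other than $1$. Since $q>r$, the monomial provided by $(*)$ must be $x^{p-r}y^{q-r}$. Thus $U_2(0)\neq0$, and the formal coordinate $z\,(U_1/U_2)^{1/r}$ brings $D$ to the required form.

\hfill $\Box$

\section{Hecke transformations}\label{hecke}

\subsection{Embedding in the ADHM moduli space}

The smooth variety $\CM(r,d)$ parametrizes stable data $B_1,B_2\in\mathrm{End}(V)$, $I_i\in V$, $J_i\in V^*$, where $\dim V=d$ and
\[
[B_1,B_2]+\sum_iI_iJ_i=0;
\]
see \cite[Chapter 2]{Na}. The locus $J=0$ parametrizes length $d$ quotients of the $\IC[x,y]$-module $M$. Requiring the kernel to be preserved by $z$ gives a closed embedding $Quot_d(M)\subset\CM(r,d)$.

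Let $\bT=(\IC^\times)^{r+2}$ act on $x,y,v_i$ with weights $\epsilon_1,\epsilon_2,u_i$. Let $c(s)$ be the weight of a box $s$, and put
\[
\xi=\epsilon_1+\epsilon_2,\qquad \varkappa=-\epsilon_1\epsilon_2 .
\]
The $\bT$-fixed points $\alpha_\lambda\in\CM(r,d)$ are indexed by all $r$-partitions. Write $[\lambda]$ for the class of $\alpha_\lambda$ and $T_\lambda$ for its tangent space. Passing to $H^{\bT_0}(\,\cdot\,)_\loc$ makes the substitution
\begin{equation}\label{eq:spec}
(\epsilon_1,\epsilon_2,u_i)=(q,-p,\deg v_i),\qquad\text{so that}\quad c(s)=\deg s .
\end{equation}
The module $H^\bT(\CM(r,d))$ is free over $H^*(B\bT)$. Hence any linear identity between classes can be specialized, provided its coefficients are regular at \eqref{eq:spec}.

\subsection{The correspondence variety}

Let $\mathcal A\subset\CM(r,d)\times\CM(r,d+1)$ parametrize pairs of sheaves $\mathcal E\supset\mathcal E'$ whose quotient is the structure sheaf of the origin. The full Hecke correspondence is $\mathcal A\times\IA^2$, by translation. So \cite[Proposition 3.1]{SV} shows that $\mathcal A$ is smooth and that its projections $\pi_1,\pi_2$ are proper. Let $\tau$ be the first Chern class of the line bundle $\mathcal E/\mathcal E'$, and define
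\[
E_l=\pi_{2*}\,\tau^l\,\pi_1^*,\qquad F_l=(-1)^r\,\pi_{1*}\,\tau^l\,\pi_2^* .
\]
These operators commute with restriction to subtori. The class $\tau$ is the difference of the two tautological first Chern classes, so
\begin{equation}\label{eq:ad}
E_l=(\mathrm{ad}\,C)^lE_0,\qquad F_l=(-\mathrm{ad}\,C)^lF_0 .
\end{equation}

Identify monomials with characters of $\bT$ and set
\[
\mathcal Y_\lambda=\sum_iv_i-(1-x)(1-y)\sum_{s\in\lambda}s
=\sum_{s\ \mathrm{addable}}s\ -\ xy\sum_{s\ \mathrm{removable}}s .
\]
For $\lambda'=\lambda+s$, let $T_{\lambda,\lambda'}$ be the tangent space to $\mathcal A$ at $(\alpha_\lambda,\alpha_{\lambda'})$. The tangent and normal characters in \cite[Section 3.4]{SV} give
\[
T_{\lambda,\lambda'}-T_\lambda=s\,\mathcal Y_\lambda^\vee-1,\qquad
T_{\lambda,\lambda'}-T_{\lambda'}=-(xys)^{-1}\mathcal Y_{\lambda'}-1 .
\]
By localization, the matrix elements of $\pi_{2*}\pi_1^*$ and $\pi_{1*}\pi_2^*$ are the ratios of Euler classes $e(T_\lambda)/e(T_{\lambda,\lambda'})$ and $e(T_{\lambda'})/e(T_{\lambda,\lambda'})$. In terms of
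\[
Y_\lambda(t)=\frac{\prod_{s\ \mathrm{addable}}(t-c(s))}{\prod_{s\ \mathrm{removable}}(t-c(s)-\xi)}
\]
this reads
\begin{equation}\label{eq:EF}
\begin{aligned}
E_l[\lambda]&=\sum_{s\ \mathrm{addable}}c(s)^l\Res_{t=c(s)}Y_\lambda(t)^{-1}\,[\lambda+s],\\
F_l[\lambda]&=-\sum_{s\ \mathrm{removable}}c(s)^l\Res_{t=c(s)+\xi}Y_\lambda(t)\,[\lambda-s].
\end{aligned}
\end{equation}

\subsection{Calabi-Yau specialization}

\begin{lemm}\label{isolated}
Let $\lambda$ be admissible. All residues in \eqref{eq:EF} are regular and nonzero at \eqref{eq:spec}, and $\alpha_\lambda$ is an isolated point of $\CM(r,d)^{\bT_0}$.
\end{lemm}

{\it Proof.} The first claim is Lemma \ref{distinct}. If $\lambda$ and $\lambda+s$ are both admissible, then $e(T_{\lambda+s})/e(T_\lambda)$ is up to sign a ratio of two such residues. By Lemma \ref{fixed} and induction, $e(T_\lambda)$ is nonzero at \eqref{eq:spec}. So $T_\lambda$ has no $\bT_0$-invariant vector.

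\hfill $\Box$

\begin{lemm}\label{vanish}
If $\lambda$ is not admissible, then $[\lambda]=0$ in $H^{\bT_0}(\CM(r,d))$.
\end{lemm}

{\it Proof.} The function
\[
\CW_0=\sum_iJ_i\,B_2^{n_i-1}B_1^{m_i-1}I_{i+1}
\]
on $\CM(r,d)$ is $\bT_0$-invariant. Suppose that $d\CW_0$ vanishes at $\alpha_\lambda$. The ADHM equations are a submersion on the stable locus. Hence there is a Lagrange multiplier $B_3\in\mathrm{End}(V)$ such that the datum of $\alpha_\lambda$ is a critical point of
\[
\mathrm{Tr}\,B_3\Big([B_1,B_2]+\sum_iI_iJ_i\Big)-\CW_0 .
\]
Since $J=0$ at this point, varying $B_1,B_2,J_i$ gives
\[
[B_3,B_1]=[B_3,B_2]=0,\qquad B_3I_i=B_2^{n_i-1}B_1^{m_i-1}I_{i+1}.
\]
Thus the projection $M\to V=M/N_\lambda$ intertwines $z$ with $B_3$, and $\lambda$ is admissible.

So for $\lambda$ not admissible, $d\CW_0$ is a nonzero $\bT_0$-invariant covector at $\alpha_\lambda$. It is then nonzero on $T_\lambda^{\bT_0}$. Therefore $\CW_0$ is not constant on the component $Y$ of the fixed locus through $\alpha_\lambda$, and $Y$ is not compact. The class of a point vanishes in the Borel-Moore homology of a connected noncompact manifold. Since $\bT_0$ acts trivially on $Y$, it vanishes equivariantly as well.

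\hfill $\Box$

{\it Proof of Theorem \ref{thmA}.} By the localization theorem and Lemma \ref{fixed}, the admissible fixed points form a basis of $\bV_M$. By Lemma \ref{isolated} they are connected components of $\CM(r,d)^{\bT_0}$, so they remain independent after pushforward. Lemmas \ref{isolated} and \ref{vanish} show that for admissible $\lambda$ the formulas \eqref{eq:EF} specialize, and that only the admissible terms survive. The operator $C$ is diagonal. This proves the first statement.

Let $U\neq0$ be a graded subspace preserved by $E_0,F_0,C$, hence by all $E_l,F_l$ in view of \eqref{eq:ad}. For $j\in\IZ$, let $E^{(j)}$ and $F^{(j)}$ be the parts of $E_0$ and $F_0$ which involve boxes of degree $j$. On each graded piece they are linear combinations of the $E_l$, respectively $F_l$, by Lagrange interpolation. So they preserve $U$. By Lemma \ref{distinct} each of them maps a basis vector to a multiple of a basis vector, and no two basis vectors are mapped to nonzero multiples of the same one.

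Let $0\neq v\in U$ have degree $d>0$, and let $[\lambda]$ occur in $v$. Choose a box $s$ such that $\lambda-s$ is admissible. Then $F^{(\deg s)}v\neq0$ by Lemma \ref{isolated}. By induction $U$ contains $[\emptyset]$. Applying the $E^{(j)}$ to $[\emptyset]$ produces every admissible $[\lambda]$, so $U=\bV_M$.

\hfill $\Box$

\section{$W$-module structure}

\subsection{Free fields}

Let $\beta^i(t)=\sum_n\beta^i_nt^{-n-1}$, $1\leq i\leq r$, be fields with
\[
[\beta^i_m,\beta^j_n]=\varkappa\,m\,\delta_{ij}\delta_{m+n,0}.
\]
Define fields $W_j$ by the Miura transformation
\[
(\xi\partial+\beta^1)\cdots(\xi\partial+\beta^r)=\sum_{j=0}^rW_j\,(\xi\partial)^{r-j}.
\]
For $\varkappa\neq0$, the fields $W_1,\dots,W_r$ strongly generate $W^k(\mathfrak{gl}_r)$, where $k+r=-\epsilon_2/\epsilon_1$. A field $X$ of weight $j$ is expanded as $\sum_nX_nt^{-n-j}$. Put
\[
b=W_1,\qquad P_2=W_1^2-2W_2,\qquad P_3=W_1^3-3W_1W_2+3W_3,
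\]
with normally ordered products.

Let $\Pi_u$ be the Fock module with $\beta^i_0=u_i-(i-1)\xi$. Let $L_u$ be the irreducible quotient of the $W^k(\mathfrak{gl}_r)$-submodule generated by its highest weight vector. The $W^k(\mathfrak{sl}_r)$-highest weight of $L_u$ is the traceless part of $u/\epsilon_1$, minus $\rho$. At \eqref{eq:spec} one has $(u_i-u_{i+1})/\epsilon_1=m_i-\frac pqn_i$, so
\begin{equation}\label{eq:Lu}
L_u\simeq L(\mu,\nu)\otimes\pi .
\end{equation}

The AGT correspondence at generic parameters will be used in the following form.

\begin{theo}[{\cite[Sections 7, 8]{SV}, \cite[Chapters 12, 14]{MO}}]\label{generic}
Over the field $\IC(\epsilon_1,\epsilon_2,u)$ there is a graded isomorphism from $\bigoplus_dH^\bT(\CM(r,d))$ to $\Pi_u$. It sends $[\emptyset]$ to the highest weight vector, and under it $E_0=b_{-1}$, $F_0=b_1$ and
\begin{equation}\label{eq:cubic}
\begin{aligned}
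\varkappa\,C={}&\frac12\sum_i\sum_{m,n>0}\big(\beta^i_{-m}\beta^i_{-n}\beta^i_{m+n}+\beta^i_{-m-n}\beta^i_m\beta^i_n\big)\\
&+\sum_i\sum_{n>0}\Big(u_i+\frac\xi2(n-1)\Big)\beta^i_{-n}\beta^i_n+\xi\sum_{i<j}\sum_{n>0}n\,\beta^i_{-n}\beta^j_n .
\end{aligned}
\end{equation}
\end{theo}

\subsection{Module structure}

By Lemma \ref{cubicmodes}, the three operators in Theorem \ref{generic} are
\begin{equation}\label{eq:modes}
E_0=b_{-1},\qquad F_0=b_1,\qquad
\varkappa\,C=\frac16P_{3,0}+\frac\xi2\sum_{n>0}(n-1)\,b_{-n}b_n-c_0,
\end{equation}
where the scalar $c_0$ is such that $C$ kills the highest weight vector. Hence they act on $L_u$ whenever $\varkappa\neq0$.

\medskip
{\it Proof of Theorem \ref{thmB}.} Let $\mathfrak F$ be the free algebra on $E_0,F_0,C$, with degrees $1,-1,0$. Consider a nonnegatively graded $\mathfrak F$-module whose degree zero part is a line $\IC v$. For $X\in\mathfrak F$, let $\langle X\rangle$ be the coefficient of $v$ in $Xv$. If the module has no proper nonzero graded submodule, it is isomorphic to
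\[
\mathfrak F\,/\,\{X:\ \langle X'X\rangle=0\ \text{for all}\ X'\in\mathfrak F\}.
\]
So such a module is determined by the functional $\langle\,\cdot\,\rangle$.

This applies to $\bV_M$ by Theorem \ref{thmA}, and to $L_u$ at \eqref{eq:spec} by Lemma \ref{irreducible}. The functional of $\bV_M$ is the specialization of that of $\bigoplus_dH^\bT(\CM(r,d))$. The functional of $L_u$ is the specialization of that of $\Pi_u$. Before specialization both take values in $\IC[\epsilon_1^{\pm1},\epsilon_2^{\pm1},u]$, and they agree by Theorem \ref{generic}. Hence $\bV_M\simeq L_u$ as graded $\mathfrak F$-modules, and $(i)$ follows from \eqref{eq:Lu}.

Part $(ii)$ follows by comparing Proposition \ref{mcm} with the classification recalled below \eqref{eq:labels}.

\hfill $\Box$

{\it Proof of Corollary \ref{euler}.} The Euler characteristic of $Quot_d(M)$ is its number of fixed points, which is the dimension of the degree $d$ part of $\bV_M$. The right hand side is the character of $L(\mu,\nu)$ from \cite{FKW,Ar1}, normalized to begin with $1$, times the character of $\pi$.

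\hfill $\Box$

\section{Framed $G$-bundles and fixed loci}

From now on $\fg$ is any simply laced simple Lie algebra.

\subsection{Uhlenbeck spaces}

The facts recalled here are taken from \cite{BFG} and \cite[Section 2]{BFN}. Let $\Bun^d$ be the moduli space of $G$-bundles on $\IP^1\times\IP^1$ with instanton number $d$, trivialized along $\Delta=\{x=\infty\}\cup\{y=\infty\}$. Equivalently, these are bundles on $\IP^2$ trivialized along the line at infinity. The variety $\Bun^d$ is smooth and connected.

A faithful representation of $G$ embeds $\Bun^d$ in an affine ADHM quotient. Let $\CU^d$ be its closure. The other models of the Uhlenbeck space differ from this one by finite bijective morphisms, which do not affect constructible sheaves. One has
\[
\CU^d=\coprod_{e\leq d}\Bun^e\times\mathrm{Sym}^{d-e}\IA^2 .
\]
Dilation of the plane contracts $\CU^d$ to a point $o$. Identify $\Bun^e$ with $\Bun^e\times\{(d-e)[0]\}\subset\CU^d$. The cohomology sheaves of $\ic_d$ are locally constant on this subset \cite[Section 7]{BFG}.

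\begin{lemm}\label{constant}
The cohomology sheaves of $\ic_d$ are constant on $\Bun^e$.
\end{lemm}

{\it Proof.} For $G=SL_2$, $\ic_d$ is a summand of the direct image of the shifted constant sheaf on $\CM(2,d)$. Over $\Bun^e$ this resolution is a Zariski locally trivial bundle of punctual Quot schemes, which proves the claim.

For $G\neq SL_2$ it will be shown that $\Bun^e$ is simply connected. The divisor of jumping vertical lines defines the factorization morphism $\Bun^e\to\mathrm{Sym}^e\IA^1$. One has $\Bun^1=\IA^2\times O_{\min}$, and the minimal nilpotent orbit $O_{\min}$ is simply connected. By factorization, the preimage $U$ of the locus of distinct points is a fiber bundle over that locus, with simply connected fiber $(\IA^1\times O_{\min})^e$.

The morphism has a section over all of $\mathrm{Sym}^e\IA^1$. For a monic polynomial $P$ of degree $e$, take the rank two ADHM datum
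\[
V=\IC[x]/(P),\quad B_1=x,\quad B_2=0,\quad I_1=1,\quad I_2=0,\quad J_1=0,
\]
with $J_2$ the coefficient of $x^{e-1}$. It is stable and costable. So it defines an $SL_2$-bundle with jumping divisor $P$, and then a $G$-bundle via a root subgroup $SL_2\subset G$.

Every loop in $U$ is homotopic to a loop in this section, and is therefore contractible in $\Bun^e$. Since $U$ is Zariski open in the smooth connected variety $\Bun^e$, the map $\pi_1(U)\to\pi_1(\Bun^e)$ is onto.

\hfill $\Box$

\subsection{The potential}\label{potential}

A framed bundle is trivial on all but finitely many lines $x=\mathrm{const}$. On the union of the remaining lines it has a unique trivialization $\tau_1$ extending the framing along $y=\infty$. Exchanging $x$ and $y$ gives a trivialization $\tau_2$. Define $S$ by $\tau_1=\tau_2S$. It is a rational $G$-valued function, regular near $(\infty,\infty)$ and equal to $1$ along $\Delta$.

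\begin{lemm}\label{regular}
The coefficients of the expansion of $S$ in $x^{-1},y^{-1}$ extend to regular functions on $\CU^d$. On $\Bun^e\times\mathrm{Sym}^{d-e}\IA^2$ they are the coefficients attached to the first factor.
\end{lemm}

{\it Proof.} On $\IA^2$ the vector bundle associated to the faithful representation is the cohomology of the ADHM monad, with maps
\[
v\mapsto\big((B_1-x)v,\,(B_2-y)v,\,Jv\big),\qquad
(v',v'',a)\mapsto-(B_2-y)v'+(B_1-x)v''+Ia .
\]
The two trivializations are
\[
\tau_1(a)=\big(0,\,(x-B_1)^{-1}Ia,\,a\big),\qquad \tau_2(a)=\big(-(y-B_2)^{-1}Ia,\,0,\,a\big),
\]
since these sections are constant along the respective lines and equal to $a$ at infinity. Adding to $\tau_1(a)$ the image of $v=(y-B_2)^{-1}(x-B_1)^{-1}Ia$ gives
\[
S=1+J(y-B_2)^{-1}(x-B_1)^{-1}I .
\]
Its coefficients are invariant polynomials. They do not change when a summand with $I=J=0$ is added.

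\hfill $\Box$

Thus \eqref{eq:potential} defines a regular function on $\CU^d$. Grade $\fg[x^{\pm1},y^{\pm1}]$ by \eqref{eq:grading} and by $\deg\fg_\alpha=-(\alpha,\sigma)$. Let $\bT_0$ act on the plane and, through the adjoint torus, on the framing, so that its action on $S$ is given by this grading. The element $xy\Lambda$ has degree zero, so $\CW$ is invariant.

\subsection{The fixed locus}

Let $\widehat G$ be the group of $\bT_0$-invariant elements of $G(\IC[x^{\pm1},y^{\pm1}])$. Since $p,q$ are coprime, conjugation by $x^\mu y^\nu$ identifies the loop group $G(\IC[\varpi^{\pm1}])$, $\varpi=x^py^q$, with $\widehat G$. Let $\bI\subset\widehat G$ be the standard Iwahori subgroup, and $\bN$ the unipotent part of the opposite one. Then $\bN$ is the open cell in the affine flag variety $\widehat G/\bI$. Standard facts about these groups can be found in \cite{Ku}.

\begin{lemm}\label{loop}
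One has $\bI\subset G(\IC[x,y])$. The group $\bN$ consists of the invariant elements of $G(\IC[x^{-1},y^{-1}])$ which equal $1$ along $\Delta$. Formula \eqref{eq:potential} defines a homomorphism $\psi:\bN\to\IC$ which is nontrivial on each of the $\ell+1$ negative simple root subgroups.
\end{lemm}

{\it Proof.} The root space of the affine root $\alpha+j\delta$ is
\[
\fg_\alpha\,x^{(\alpha,\mu)+jp}\,y^{(\alpha,\nu)+jq}.
\]
The two exponents are linear in the root, and equal $m_i,n_i$ on the simple affine roots. So both are positive for positive roots and both are negative for negative roots. The group $\bI$ is generated by the maximal torus and the positive root subgroups, and $\bN$ by the negative root subgroups. This gives the first claim and one inclusion in the second.

Conversely, an invariant element of $G(\IC[x^{-1},y^{-1}])$ normalizes the degree zero part of $\fg[x^{-1},y^{-1}]$, which is the opposite Iwahori subalgebra. So it lies in the opposite Iwahori subgroup. If its constant term is $1$, it lies in $\bN$.

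Finally, $xy\Lambda$ is a sum of nonzero root vectors for all the simple affine roots. So $\psi(S)$ depends only on the components of $\log S$ along the negative simple roots, and depends nontrivially on each. These components are additive on $\bN$.

\hfill $\Box$

Let $X=(\CU^d)^{\bT_0}$. It is the disjoint union of the smooth varieties $(\Bun^e)^{\bT_0}$, $e\leq d$. Their connected components will be called the \emph{strata} of $X$.

\begin{prop}\label{schubert}
The map $S$ is a finite injective morphism $X\to\bN$. For each stratum $Y$ there is an element $w$ of the affine Weyl group such that
\[
S(\overline Y)=\bN\cap\overline{\bI w\bI/\bI}.
\]
One has $w=1$ only for $Y=\{o\}$.
\end{prop}

{\it Proof.} The jumping lines of a fixed bundle form a finite invariant set, so they can only be $x=0$ and $y=0$. Hence $\tau_1$ is defined on $\{x\neq0\}$ and $\tau_2$ on $\{y\neq0\}$. Then $S\in\bN$ by Lemma \ref{loop}. These two open sets cover $\IP^1\times\IP^1$ minus the origin. Since $G$ is reductive, a $G$-bundle on a punctured smooth surface extends uniquely over the puncture. So $S$ determines the framed bundle, and $S$ is injective on $X$.

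The matrices $B_1,B_2$ are nilpotent at points of $X$, so $S$ has bounded degree there. The variety $X$ is an affine cone, the coefficients of $S-1$ are homogeneous, and their only common zero is $o$. Hence $S$ is finite.

Let $\bN_w=\bN\cap\bI w\bI$. This is open in a Schubert cell, hence irreducible. For $S\in\bN_w$ one can write $S=g\,\dot w\,g'$, where $\dot w$ is a fixed representative of $w$ and $g,g'\in\bI$ depend regularly on $S$. Glue the trivial bundles on $\{x\neq0\}$ and $\{y\neq0\}$ by $S$. This gives a family of framed bundles on the complement of the origin, parametrized by $\bN_w$. Since $g,g'\in G(\IC[x,y])$, its restriction to $\IA^2\setminus\{0\}$ is isomorphic to the constant family glued by $\dot w$. It therefore extends over the origin as a family. Its members are $\bT_0$-fixed, and the resulting morphism $\bN_w\to\coprod_e(\Bun^e)^{\bT_0}$ is a section of $S$. Its image lies in one connected component.

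It follows that $S(Y)$ is a finite union of sets $\bN_w$. As $Y$ is irreducible, one of them is dense in $S(Y)$. Taking closures gives the formula, and the last claim follows from injectivity.

\hfill $\Box$

\section{Vanishing cycles}

\subsection{The canonical maps}

Let $j:\CW^{-1}(0)\to\CU^d$ and $i_o:\{o\}\to\CU^d$ be the inclusions. For a $\bT_0$-equivariant constructible complex $\CG$ put
\[
\phi_\CW\CG=j^*R\Gamma_{\{\mathrm{Re}\,\CW\geq0\}}\CG .
\]
The morphisms $j^!\to\phi_\CW\to j^*$ induce maps
\begin{equation}\label{eq:three}
H^*_{\bT_0}(i_o^!\CG)\longrightarrow H^*_{\bT_0}(\phi_\CW\CG)\longrightarrow H^*_{\bT_0}(i_o^*\CG),
\end{equation}
natural in $\CG$. Since $\CU^d$ is a cone with vertex $o$, for $\CG=\ic_d$ the outer terms are $IH^*_{\bT_0,c}(\CU^d)$ and $IH^*_{\bT_0}(\CU^d)$. The composition is the map which forgets supports. This defines \eqref{eq:maps}.

The following is the specialization to $\bT_0$ of the integral form of the AGT correspondence.

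\begin{theo}[{\cite[Theorem 1.4.1 and Section 8.1]{BFN}}]\label{bfn}
The spaces $\bM$ and $\bM^\vee$ are modules over $W^k(\fg)$, with $k+h=p/q$. They are the Verma module and the dual Verma module with highest weight $\sigma/q-\rho$. The map $\bM\to\bM^\vee$ which forgets supports is a homomorphism.
\end{theo}

This map is the identity in degree zero, so its image is $L(\mu,\nu)$. The sign convention for the action on the framing does not affect the statement, since the Chevalley involution of $G$ exchanges $\sigma$ and $-\sigma$.

\subsection{Reduction to the fixed locus}

Let $i:X\to\CU^d$ be the inclusion. Factor it as $i=g\circ f$ through the attracting set of $\bT_0$, which is closed because $\CU^d$ is affine. The hyperbolic restriction of $\ic_d$ is $\CK=f^*g^!\ic_d$. By Braden's theorem \cite{Br}, applied to approximations of the Borel construction, $\CK$ is equivariantly a direct sum of shifts of simple perverse sheaves.

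\begin{lemm}\label{summands}
$(i)$ The cones of the natural morphisms $\ic_d\to i_*i^*\ic_d\leftarrow i_*\CK$ are annihilated by a power of $\hbar$.

$(ii)$ Every simple summand of $\CK$ is, up to shift, the intersection complex $\ic(\overline Y)$ of a stratum $Y$ with constant coefficients.
\end{lemm}

{\it Proof.} $(i)$ Both cones are obtained by $\IC[\hbar]$-linear functors from complexes on open subsets without fixed points. The class $\hbar$ is nilpotent in the equivariant cohomology of such a subset.

$(ii)$ The torus acts trivially on $X$. For an equivariant complex $\CG$ on $X$, take the sum of all its higher direct images along $X\times B\bT_0\to X$. Let $\CH_\loc(\CG)$ be the quotient of this sheaf by $\hbar-1$. By $(i)$,
\[
\CH_\loc(\CK)\simeq\CH_\loc(i^*\ic_d).
\]
On a stratum, the right hand side is an iterated extension of constant sheaves, by Lemma \ref{constant} and the spectral sequence starting from $\CH^*(i^*\ic_d)\otimes\IC[\hbar]$. So it is a unipotent local system. The left hand side is the direct sum of the ordinary cohomology sheaves of the simple summands $\CF$ of $\CK$.

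Hence the cohomology sheaves of each $\CF$ are unipotent local systems on every stratum. The support of $\CF$ is irreducible, so it is the closure of one stratum. The local system defining $\CF$ is irreducible and unipotent, so it is trivial.

\hfill $\Box$

\begin{lemm}\label{whittaker}
If $Y\neq\{o\}$ is a stratum, then $\phi_\CW\,\ic(\overline Y)=0$.
\end{lemm}

{\it Proof.} Let $Z=S(\overline Y)$. The morphism $S$ is finite and injective, so $S_*\ic(\overline Y)=\ic(Z)$. Also $\CW=\psi\circ S$ on $X$, and vanishing cycles commute with finite direct images. So it suffices to show that $\phi_\psi\ic(Z)=0$.

By Proposition \ref{schubert}, $Z$ is the intersection of $\bN$ with the Schubert variety of some $w\neq1$. Choose a simple reflection $s_a$ with $s_aw<w$. The Schubert variety is stable under left multiplication by the corresponding minimal parabolic subgroup. In particular it is stable under the negative simple root subgroup $U_a\simeq\IA^1$. Since $U_a\subset\bN$, so is $Z$. By Lemma \ref{loop}, the action gives an isomorphism
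\[
U_a\times\big(Z\cap\psi^{-1}(0)\big)\simeq Z
\]
under which $\psi$ is a linear coordinate on the first factor. Up to shift, $\ic(Z)$ is pulled back from the second factor. So it has no vanishing cycles.

\hfill $\Box$

{\it Proof of Theorem \ref{thmD}.} By Lemma \ref{summands}$(i)$, the sequences \eqref{eq:three} for $\CG=\ic_d$ and for $\CG=i_*\CK$ are isomorphic after localization. Write $\CK=\CK_o\oplus\CK'$, where $\CK_o$ is the sum of the simple summands supported at $o$. For $\CK_o$ both maps in \eqref{eq:three} are isomorphisms. For $\CK'$ the middle term vanishes, by Lemmas \ref{summands}$(ii)$ and \ref{whittaker}. Hence the first map in \eqref{eq:maps} is surjective and the second is injective. So $\bV_\Lambda$ is identified with the image of $\bM\to\bM^\vee$, which is $L(\mu,\nu)$ by Theorem \ref{bfn}.

\hfill $\Box$

\appendix

\section{From Hecke transformations to $W$}

This appendix proves the two statements about free fields used in the proof of Theorem \ref{thmB}. The parameters are arbitrary complex numbers with $\varkappa\neq0$.

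\subsection{The cubic operator}

\begin{lemm}\label{cubicmodes}
The expressions for $\varkappa\,C$ in \eqref{eq:cubic} and \eqref{eq:modes} agree on $\Pi_u$. Moreover, for $n\neq0$,
\begin{equation}\label{eq:comm}
[b_n,P_{3,0}]=3\varkappa n\big(P_{2,n}-\xi(r-1)(n-1)b_n\big),\qquad
[b_n,P_{2,m}]=2\varkappa n\,b_{n+m}+\text{a scalar}.
\end{equation}
\end{lemm}

{\it Proof.} Expanding the Miura transformation gives
\[
\begin{aligned}
P_2&=\sum_i(\beta^i)^2-2\xi\sum_i(i-1)\,\partial\beta^i,\\
P_3&=\sum_i(\beta^i)^3-3\xi\sum_{i<j}\beta^i\partial\beta^j-3\xi\sum_i(i-1)\,\beta^i\partial\beta^i+3\xi^2\sum_i\binom{i-1}2\partial^2\beta^i .
\end{aligned}
\]
The commutators follow from $[b_n,\beta^i(t)]=\varkappa n\,t^{n-1}$.

Put $H_i=\sum_{n>0}\beta^i_{-n}\beta^i_n$ and compute $\frac16P_{3,0}$ modulo scalars. The first term of $P_3$ contributes the first line of \eqref{eq:cubic} and $\sum_i\beta^i_0H_i$. The third contributes $\xi\sum_i(i-1)H_i$. Together they give the first line and $\sum_iu_iH_i$. The fourth contributes a scalar. The second contributes
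\[
\frac\xi2\sum_{n>0}\Big(n\sum_{i<j}\big(\beta^i_{-n}\beta^j_n-\beta^j_{-n}\beta^i_n\big)+b_{-n}b_n-\sum_i\beta^i_{-n}\beta^i_n\Big).
\]
Adding $\frac\xi2\sum_{n>0}(n-1)b_{-n}b_n$ turns this into the remaining terms of \eqref{eq:cubic}.

\hfill $\Box$

\subsection{Irreducibility}

The next lemma is known; see \cite{ALY}. A short proof is included.

\begin{lemm}\label{generation}
The vertex algebra $W^k(\mathfrak{gl}_r)$ is generated by $b$, $P_2$ and $P_3$.
\end{lemm}

{\it Proof.} For a differential polynomial $X$ in the $\beta^i$, let $\overline X$ be obtained by setting all derivatives to zero. This operation is multiplicative for normally ordered products. The mode $P_{3,-1}$ raises the weight by one and the number of factors by at most one. Hence only its terms $3(\beta^i_{-1})^2\beta^i_1$ contribute to the part without derivatives, and
\[
\overline{P_{3,-1}X}=3\varkappa\sum_i(\beta^i)^2\,\frac{\partial\overline X}{\partial\beta^i}.
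\]
So for $X_j=(P_{3,-1})^{j-1}b$, the polynomial $\overline{X_j}$ is a nonzero multiple of the $j$-th power sum. For $j\leq r$, write $X_j$ as a multiple of $W_j$ plus a normally ordered differential polynomial in $W_1,\dots,W_{j-1}$. Since $\overline{W_j}$ is the $j$-th elementary symmetric polynomial, the multiple is nonzero. The claim follows by induction on $j$.

\hfill $\Box$

\begin{lemm}\label{irreducible}
No proper nonzero graded subspace of $L_u$ is preserved by the three operators \eqref{eq:modes}.
\end{lemm}

{\it Proof.} Let $U$ be a graded subspace preserved by $b_{\pm1}$ and $C$. By \eqref{eq:comm}, the commutators $[b_{\pm1},C]$ show that $P_{2,\pm1}$ preserve $U$. Commutators with these give all $b_n$. Then \eqref{eq:modes} gives $P_{3,0}$, and \eqref{eq:comm} gives $P_{2,n}$ for $n\neq0$.

The field $P_2/2\varkappa$ is a conformal vector. Call its modes $L_n$. The operator $L_0$ preserves $U$ because $U$ is graded. The fields all of whose modes preserve $U$ form a vertex subalgebra. It contains $b$ and $P_2$, hence all fields of weight at most two. Modulo modes of such fields, $[L_n,P_{3,0}]=2nP_{3,n}$. So the subalgebra contains $P_3$. By Lemma \ref{generation}, $U$ is a $W^k(\mathfrak{gl}_r)$-submodule of the irreducible module $L_u$.

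\hfill $\Box$

\end{document}
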